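# Commuting rational maps and abelian dynamical Galois groups in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the separable rational maps over a global function field $K$ that have a virtually abelian dynamical Galois group. This proves the conjecture of Ferraguti, Ingram and Pagano, and extends it from polynomials to rational maps. We also prove that $K^{\rm ab}$ has the Bogomolov property for the canonical height of every rational map. The main geometric step is an extension of Ritt's theorem on commuting rational functions to every characteristic, with no tameness or separability assumption.

## 1. Introduction

Let $K$ be a global function field of characteristic $p$, let $f\in K(x)$ have degree at least $2$, and let $\alpha\in\mathbb P^1(K)$. The *dynamical Galois group* $G_\infty(f,\alpha)$ is the group of permutations that $G_K=\operatorname{Aut}(\bar K/K)$ induces on the backward orbit $\bigcup_n f^{-n}(\alpha)$. The point $\alpha$ is *exceptional* if this orbit is finite.

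Ferraguti and Lido [FL] determined when this group is as large as possible for $f=x^q+ax+b$. Their method works because the iterates of the Carlitz polynomial $x^q+tx$ generate abelian extensions, which class field theory describes. We determine all separable maps that generate abelian extensions in this way.

Call $f$ *isotrivial* if it is conjugate over $\bar K$ to a map in $\bar{\mathbb F}_p(x)$. In that coordinate its preperiodic points are exactly the constant points. Call $f$ a *Drinfeld–Lattès map* if, after conjugation over $\bar K$,
$$f(z^m)=\psi(z)^m,\qquad p\nmid m,\quad \psi\in\bar K[z]\text{ additive},\quad \psi'(0)\notin\bar{\mathbb F}_p. \tag{1}$$
We allow $m=1$. The assignment $T\mapsto\psi$ defines a Drinfeld $\mathbb F_p[T]$-module of generic characteristic and rank $r$, where $\deg f=p^r$. We say that $f$ is *CM* if the endomorphism ring of this module has rank $r$ over $\mathbb F_p[T]$. For example, $x^q+ax+b$ is a CM Drinfeld–Lattès map whenever $a$ is nonconstant.

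### Previous results

Over number fields, the classification of abelian dynamical Galois groups conjectured by Andrews and Petsche [AP] was recently proved by Ferraguti–Pagano [FP] and by Ji–Song–Xie [JSX]. The paper [FP] also proves the Bogomolov property of $K^{\rm ab}$ for canonical heights. These proofs use rigidity theorems for complex rational maps.

Over global function fields, Ferraguti, Ingram and Pagano [FIP, Conjecture 1.3] conjectured that a separable polynomial has virtually abelian $G_\infty(f,\alpha)$ in exactly two cases: the pair is conjugate to a constant pair, or $f$ is a CM Drinfeld–Lattès map and $\alpha$ is preperiodic. They settled the case of maps of degree less than $p$ with a superattracting fixed point, and the case of maps already known to come from Drinfeld modules. The Bogomolov property of $K^{\rm ab}$ for Drinfeld modules is due to David and Pacheco [DP].

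Commuting complex rational functions were classified by Ritt [Ri] in 1923. In positive characteristic, Masuda and Zieve [MZ] treated the case where one map has degree one, as a first step. I know of no earlier general classification.

### New results

**Theorem A.** *Let $f\in K(x)$ be separable of degree at least $2$, and let $\alpha\in\mathbb P^1(K)$ be nonexceptional. The following are equivalent.*

1. *$G_\infty(f,\alpha)$ is virtually abelian.*
2. *For some finite extension $K'/K$, infinitely many points of the backward orbit of $\alpha$ lie in $\mathbb P^1(K'^{\,\rm ab})$.*
3. *The point $\alpha$ is preperiodic, and $f$ is isotrivial or a CM Drinfeld–Lattès map.*

This proves the conjecture of [FIP]. (If $\alpha\neq\infty$ is exceptional for a separable polynomial, the pair is conjugate to $(x^d,0)$ and the conjecture is trivial.) In particular, if $\deg f$ is not a power of $p$, or if $f$ is not conjugate to a polynomial, only constant pairs occur. In degree $p$, the only nonisotrivial maps that occur are conjugate to $x(x^{(p-1)/m}+a)^m$ with $m\mid p-1$. These are the degree-$p$ polynomials of [FL] and their quotients.

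**Theorem B.** *Let $f\in K(x)$ have degree at least $2$. It may be inseparable.*

1. *There is $\varepsilon>0$ such that $\hat h_f(y)\ge\varepsilon$ for every nonpreperiodic $y\in\mathbb P^1(K^{\rm ab})$.*
2. *If $\mathbb P^1(K^{\rm ab})$ contains infinitely many preperiodic points, then $f$ is isotrivial or a CM Drinfeld–Lattès map. Conversely, for these maps all preperiodic points are abelian over one finite extension of $K$.*

Now let $k$ be any algebraically closed field, of characteristic $p\geq0$. An *affine structure* on $\mathbb P^1_k$ consists of a finite Galois cover $\pi:Y\to\mathbb P^1$ of smooth projective curves, with group $\Gamma$, and a $\Gamma$-stable open set $\mathbf G\subset Y$ isomorphic to $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve. A map $f$ is *affine* for this structure if $f\pi=\pi\psi$, where $\psi$ acts on $\mathbf G$ as a group endomorphism followed by a translation. It is *dynamically affine* if it is affine for some structure. Powers of maps denote iterates.

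**Theorem C.** *Let $f,g\in k(x)$ be commuting maps of degree at least $2$. Then one of the following holds.*

1. *$f^a=g^b$ for some $a,b\ge1$.*
2. *$p>0$ and, after a simultaneous conjugation and possibly exchanging $f$ and $g$, we have $f,g\in\mathbb F_q(x)$ and $g^b=f^a\circ x^q$ for some power $q>1$ of $p$ and some $a\ge0$, $b\ge1$.*
3. *$f$ and $g$ are affine for the same affine structure.*

### Method and credits

The idea of combining the congruences of Amoroso–Zannier [AZ] with equidistribution, so as to trap small abelian points on invariant curves, is that of [FP]; see also [JSX]. The classification of invariant curves used in [FP] is unavailable in characteristic $p$. We show directly that the curves are either equivalence relations or graphs of Frobenius lifts commuting with $f$. Sections 2–4 prove the rigidity statements needed for these two objects.

Galois closures of genus at most one appear in Pakovich's work on complex semiconjugacies [Pa]. The slope argument in Section 3 is inspired by Willis's theory of commuting automorphisms of totally disconnected groups [Wi]. Beyond standard facts, we use two theorems: equidistribution over function fields [Gu] and adelic openness for Drinfeld modules [PR].

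## 2. Towers of genus at most one

In Sections 2–4, $k$ is algebraically closed of characteristic $p\ge0$. Let $\Omega$ be an algebraic closure of $k(x)$. The group $\mathcal A=\operatorname{Aut}(\Omega/k)$ is transitive on $\Omega\setminus k$. Let $L\subset\Omega$ be the perfect closure of $k(x)$. If $p=0$, read every power $p^c$ as $1$.

**Curves.** A finite extension $E/L$ is the perfect closure of $E^s$, the separable closure of $k(x)$ in $E$. Let $\pi_E:Y_E\to\mathbb P^1$ be the cover with function field $E^s$. The *genus* of $E$ is that of $Y_E$. The function fields over $k$ with perfect closure $E$ are the fields $(E^s)^{p^c}$ with $c\in\mathbb Z$, and they all have the same genus. Riemann–Hurwitz therefore gives:
$$\text{if $E$ has genus $\ge2$, $\gamma\in\mathcal A$ and $\gamma E\subset E$, then $\gamma E=E$.}\tag{2}$$

**Perfect maps.** A *perfect map* is a nonconstant element $g=r(x^{1/p^j})$ of $L$. Perfect maps act on $\mathbb P^1(\Omega)$ and can be composed. The separable degree $\deg_s g$ is the size of a general fibre. It equals $1$ exactly when $g=\mu(x^{p^c})$ with $\mu\in\mathrm{PGL}_2(k)$ and $c\in\mathbb Z$.

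For perfect closures $F,F'\subset\Omega$ of function fields of curves, put $[F:F']=[FF':F']/[FF':F]$. This relative degree is multiplicative and $\mathcal A$-invariant. Hence
$$[F:\gamma F]=[L:\gamma L]\qquad(\gamma\in\mathcal A).\tag{3}$$
If $\gamma x=g(x)$ for a perfect map $g$, this number is $\deg_s g$.

**Lemma 2.1.** *Let $p>0$ and $\varphi=\mu(x^{p^c})$ with $c\ne0$. After a Möbius conjugation, $\varphi=x^{p^c}$, and every rational map commuting with $\varphi$ is then defined over $\mathbb F_{p^{|c|}}$.*

*Proof.* Replacing $\varphi$ by its inverse, assume $q=p^c>1$. By Lang's theorem, $\mu=\nu^{-1}\nu^{(q)}$ for some $\nu\in\mathrm{PGL}_2(k)$. Then $\nu\varphi\nu^{-1}=x^q$. A rational map commutes with $x^q$ exactly when it lies in $\mathbb F_q(x)$. ∎

In particular, a rational map of degree at least $2$ that is not dynamically affine has separable degree greater than $1$.

**Stable extensions.** Let $E/L$ be Galois, possibly infinite. For $y\in\Omega\setminus k$ put $E_y=\gamma E$, where $\gamma\in\mathcal A$ and $\gamma x=y$. This does not depend on the choice of $\gamma$, and $\gamma' E_y=E_{\gamma' y}$ for all $\gamma'\in\mathcal A$.

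Call $E$ *$g$-stable* if $E_{g(x)}\subset E$. Then $E_{g(y)}\subset E_y$ for all $y$. When $E$ is finite and $g$ is rational, stability means that $g$ lifts to a self-map of $Y_E$.

A *flat tower* is an infinite Galois extension of $L$ whose finite subextensions all have genus at most $1$.

We will twice use the following remark.

> $(*)$ If $\chi$ is a polynomial and $\chi(z+v)-\chi(z)$ is constant for more than $\deg\chi$ values of $v$, then $\chi$ is an affine map of $\mathbb G_a$.

Indeed, $\chi(z+w)-\chi(z)-\chi(w)+\chi(0)$ then vanishes identically.

**Proposition 2.2.** *For every flat tower $\mathcal E$ there is an affine structure with the following property. Every nonconstant $f\in k(x)$ for which $\mathcal E$ is $f$-stable is affine for this structure.*

*Proof.* Let $E$ range over the finite Galois subextensions of $\mathcal E$, and put $\Gamma_E=\operatorname{Gal}(E/L)$. Given $f$, fix $\gamma\in\mathcal A$ with $\gamma x=f(x)$, and put $E^*=L\cdot\gamma E\subset\mathcal E$. Then $E^*/L$ is Galois, and its group embeds in $\Gamma_E$. The automorphism $\gamma$ induces compatible morphisms
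$$\psi_E:Y_{E^*}\to Y_E,\qquad \pi_E\psi_E=f\pi_{E^*}.$$
In each case below, the structure is given by a subextension $E_0$ that depends only on $\mathcal E$.

*Case 1: some $E$ has genus one.* A quotient of $Y_E$ by a subgroup of $\Gamma_E$ has genus one exactly when the subgroup consists of translations. So $\mathcal E$ has a smallest subextension $E_0$ of genus one, and it is Galois. The field $E_0^*$ has genus one and degree at most $[E_0:L]$, so $E_0^*=E_0$. Thus $f$ lifts to a self-map of an elliptic curve, and every such map is affine.

From now on every $E$ has genus zero. The ramification indices over the branch points of a Galois cover $\mathbb P^1\to\mathbb P^1$ satisfy
$$\sum_b(1-1/e_b)<2.\tag{4}$$
So the whole tower has at most three branch points. Let $S\subset\mathbb P^1$ consist of those whose ramification indices are unbounded, and put $S_E=\pi_E^{-1}(S)$.

The set $S$ is nonempty, since otherwise $Y_{E'}\to Y_E$ would be a nontrivial étale cover of $\mathbb P^1$ for large $E\subsetneq E'$. Applying (4) to $Y_{E'}\to Y_E$ with $E'$ large gives $|S_E|\le2$. Multiplicativity of ramification indices in $\pi_E\psi_E=f\pi_{E^*}$ gives $f^{-1}(S)\subset S$. Hence $\psi_E^{-1}(S_E)\subset S_{E^*}$.

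*Case 2: $|S_E|=2$ for large $E$.* Let $E_0$ be the fixed field of the subgroup of $\operatorname{Gal}(\mathcal E/L)$ fixing both points. It is the smallest $E$ with $|S_E|=2$. Since $|S_{E_0^*}|\ge2$, we again get $E_0^*=E_0$. Then $\psi_{E_0}$ maps $Y_{E_0}\setminus S_{E_0}\cong\mathbb G_m$ to itself, so it is affine.

*Case 3: $|S_E|=1$ for all $E$.* Now $\Gamma_E$ acts on $Y_E\setminus S_E\cong\mathbb A^1$. Let $V_E$ be its subgroup of translations. If every $V_E$ were trivial, every $\Gamma_E$ would be a group of rotations. The tower would then be totally ramified over a second point, contrary to $|S|=1$. So $p>0$, and for large $E$ the normal Sylow $p$-subgroup $V_E$ is nontrivial.

For such $E\subset E'$, the group $\operatorname{Gal}(E'/E)$ consists of translations. Otherwise it contains some $z\mapsto az+b$ with $a\ne1$. Being normal, it then contains the commutators $(a-1)V_{E'}=V_{E'}$, which forces $p\nmid|\Gamma_E|$.

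It follows that $E_0=E^{V_E}$ is independent of large $E$, and that $|V_E|\to\infty$. The field $E_0$ is the largest Galois subextension of degree prime to $p$. Hence $E_0^*\subset E_0$, and $\gamma$ induces a polynomial lift $\psi$ of $f$ to $Y_{E_0}$.

For large $E$, put $E'=E_0\cdot\gamma E$, so that $[E':E_0]\le[E:E_0]$. Then $\gamma$ induces a polynomial $\chi:Y_{E'}\to Y_E$ with $\theta\chi=\psi\theta'$. Here $\theta$ and $\theta'$ are the quotients by $V_E$ and $V_{E'}$, which are affine maps of $\mathbb G_a$. Comparing degrees gives
$$\deg\chi\le\deg f,\qquad |V_{E'}|\ge|V_E|/\deg f.$$
For $v\in V_{E'}$, the polynomial $\chi(z+v)-\chi(z)$ takes values in $V_E$, so it is constant. By $(*)$, $\chi$ is affine when $E$ is large. Since $\theta'$ is surjective, $\psi$ is affine too. ∎

**Corollary 2.3.** *If $f\in k(x)$ has degree at least $2$ and is not dynamically affine, then there is a largest finite $f$-stable Galois extension of $L$. It has genus zero.*

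*Proof.* Since $\deg_s f>1$, (2) and (3) show that every finite $f$-stable Galois extension has genus at most $1$. Composita of such extensions are $f$-stable. By Proposition 2.2, their union is finite over $L$. If it had genus one, $f$ would be dynamically affine. ∎

## 3. Commuting maps

**Proposition 3.1.** *Let $f,g$ be commuting perfect maps with $\deg_s f>1$. Then one of the following holds.*

*(a) Some flat tower is both $f$-stable and $g$-stable.*

*(b) $g^b=f^a\circ\varphi$ for some $a\ge0$, $b\ge1$ and some perfect map $\varphi$ commuting with $f$ and $g$. Moreover, either $\varphi=x$, or $p>0$ and $\varphi=\mu(x^{p^c})$ with $c\ne0$.*

*Proof.* The substitutions $f^*:x\mapsto f(x)$ and $g^*:x\mapsto g(x)$ are commuting $k$-endomorphisms of $L$. They extend to commuting automorphisms of the direct limit $M$ of $L\to L\to\cdots$ under $f^*g^*$. The field $M$ is algebraic over the first copy of $L$, and we embed it in $\Omega$ over $L$.

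For $u=(i,j)\in\mathbb Z^2$ put $\Phi^u=(f^*)^i(g^*)^j$. Then $\Phi^uL\subset\Phi^{v}L$ whenever $u\ge v$ coordinatewise. With $d=\deg_s f$ and $e=\deg_s g$, we have $[L:\Phi^uL]=d^ie^j$.

Let $L\langle u\rangle$ be the compositum of the fields $\Phi^{nu}L$ for $n\ge0$. Call $u$ *bounded* if $L\langle u\rangle/L$ is finite. Define
$$\theta=\sup\{a/b:\ a\ge0,\ b\ge1,\ (-a,b)\text{ is bounded}\}.$$
The vector $(0,1)$ is bounded. If $u=(-a,b)$ is bounded, then $\Phi^u$ maps $L\langle u\rangle$ into itself, so $d^{-a}e^b\ge1$ by (3). Hence $0\le\theta<\infty$.

*Step 1: the supremum is attained.* Fix $\eta>0$ with $d^\eta<2$. We claim that $u=(-a,b)$, with $a\geq0$ and $b\geq1$, is bounded whenever $a<\theta b+\eta$.

Choose a bounded $v=(-a',b')$ with $a<(a'/b')b+\eta$. Let $F_n$ be the compositum of the $\Phi^{iu}L$ for $0\le i\le n$, and put $s=\lceil a'+n\eta\rceil$. For such $i$ and $j=\lfloor ib/b'\rfloor$, we have $ib\ge jb'$ and $ia\le ja'+s$. This says that $iu\ge jv-(s,0)$. Therefore $F_n\subset\Phi^{(-s,0)}L\langle v\rangle$, and (3) gives
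$$[F_n:L]\le d^s\,[L\langle v\rangle:L]=O(d^{\,n\eta}).$$
A strictly increasing chain would have $[F_n:L]\ge2^n$. So $F_{n+1}=F_n$ for some $n$. Then $\Phi^uF_n\subset F_n$, which proves the claim.

If $\theta$ were irrational, there would be $a,b$ with $\theta b<a<\theta b+\eta$, contradicting the definition of $\theta$. So $\theta=a/b$ is rational, and $u=(-a,b)$ is bounded by the claim.

Fix this $u$. Put $F=L\langle u\rangle$, and let $\Psi\in\mathcal A$ extend $\Phi^u$. Each of $\Psi$, $f^*$, $g^*$ maps $F$ into itself. Let $\mathcal S$ be the set of finite Galois extensions $E/F$ with $\Psi E\subset E$. It is closed under composita.

*Step 2: the degrees in $\mathcal S$ are unbounded.* Put
$$B=\bigcup_{j\geq0}\Psi^{-j}F,\qquad B_n=(f^*)^{-n}B.$$
Then $B\subset B_n$ and $\Psi B_n=B_n$. Each $(f^*)^{-1}\Psi^{-j}F$ has degree $d$ over $\Psi^{-j}F$, so $[B_1:B]\le d$.

Suppose $B_1=B$. Then $(f^*)^{-1}F\subset\Psi^{-j}F$ for some $j\ge1$, so $\Phi^{(-ja-1,\,jb)}$ maps $F$ into itself. This makes $(-ja-1,jb)$ bounded, contradicting the definition of $\theta$. Hence $[B_n:B]=[B_1:B]^n$ tends to infinity.

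Let $B(\xi)$ be the Galois closure of $B_n/B$. It is preserved by $\Psi$. For large $j$, the field $F'=\Psi^{-j}F$ contains the coefficients of the minimal polynomial of $\xi$ over $B$, and $F'(\xi)$ contains all its roots and also $\Psi\xi$. Then $\Psi^j(F'(\xi))$ belongs to $\mathcal S$ and has degree at least $[B_n:B]$ over $F$.

*Step 3: conclusion.* Let $\mathcal F$ be the union of the fields in $\mathcal S$. It is an infinite Galois extension of $F$.

If $E/F$ is Galois, the field $\Phi^vE$ does not depend on how $\Phi^v$ is extended to $\Omega$. Hence $\Psi\Phi^vE=\Phi^v\Psi E$. For $E\in\mathcal S$ and $v\ge0$, it follows that $F\cdot\Phi^vE\in\mathcal S$. Thus $\Phi^v\mathcal F\subset\mathcal F$ for all $v\ge0$. Since $F\subset M$ is finite over $L$, we can choose $w\ge0$ with
$$\Phi^wF\subset L\subset F.$$

Suppose every $E\in\mathcal S$ has genus at most $1$. Then $\mathcal E=L\cdot\Phi^w\mathcal F\subset\mathcal F$ is a flat tower, and $\Phi^v\mathcal E\subset\mathcal E$ for all $v\ge0$. This gives (a).

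Suppose instead that some $E\in\mathcal S$ has genus at least $2$. Then $\Psi E=E$ by (2), so $\Psi F=F$ by (3). Thus $\Psi$ permutes the finitely many fields between $\Phi^wF$ and $F$, and some power $\Psi^n$ preserves $L$.

Put $\varphi=\Psi^nx$. This perfect map commutes with $f$ and $g$, and satisfies $g^{nb}=f^{na}\circ\varphi$. It has separable degree $1$, so $\varphi=\mu(x^{p^c})$. If $\varphi$ is a Möbius map, then $\Psi^n$ preserves $E^s$ and induces an automorphism of $Y_E$. That automorphism has finite order, so replacing $n$ by a multiple makes $\varphi=x$. This gives (b). ∎

**Proof of Theorem C.** If $\deg_s f=1$, Lemma 2.1 gives case 2. Otherwise apply Proposition 3.1. Alternative (a) gives case 3, by Proposition 2.2. Alternative (b) gives case 1 if $\varphi=x$. In the remaining case, Lemma 2.1 gives case 2, with $f$ and $g$ exchanged if $c<0$. ∎

## 4. Invariant equivalence relations

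Let $f\in k(x)$ have degree at least $2$. An *$f$-relation* is a reduced curve $\Sigma\subset\mathbb P^1\times\mathbb P^1$ over $k$, with no horizontal or vertical component, such that:

- the condition $(y,z)\in\Sigma(\Omega)$ defines an equivalence relation $y\sim z$ on $\Omega\setminus k$;
- $f$ maps each class injectively into a class.

The group $\mathcal A$ preserves $\sim$, so all classes have the same finite size. Thus $f$ maps each class bijectively onto a class. In particular, $(f,f)$ permutes the components of $\Sigma$.

**Proposition 4.1.** *If $f$ is not dynamically affine, there are only finitely many $f$-relations.*

*Proof.* Let $E$ be the field of Corollary 2.3, with Galois group $\Gamma$ and curve $Y\cong\mathbb P^1$. Fix $\gamma\in\mathcal A$ with $\gamma x=f(x)$. It induces a lift $\psi:Y\to Y$ of $f$.

Let $\Sigma$ be an $f$-relation. The compositum $E'=\prod_{y\sim x}E_y$ is finite and Galois over $L$. It is $f$-stable, because
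$$E'_{f(x)}=\prod_{y\sim x}E_{f(y)}\subset E'.$$
By maximality, $E'=E$. Using the action of $\mathcal A$ and the symmetry of $\sim$, we get $E_y=E_z$ whenever $y\sim z$.

The group $\{\mu\in\mathcal A:\mu x\sim x\}$ therefore preserves $E$. Its image $H_\Sigma$ in $\operatorname{Aut}(E/k)$ is finite and contains $\Gamma$. The $H_\Sigma$-orbit of $x$ is the class of $x$, so $H_\Sigma$ determines $\Sigma$. An automorphism of $E$ sends $E^s$ to some $(E^s)^{p^c}$, so an automorphism of finite order preserves $E^s$. We may thus regard $H_\Sigma$ as a subgroup of $\operatorname{Aut}Y$.

If $\mu x\sim x$, then $\mu\gamma x=f(\mu x)\sim\gamma x$, and so $\gamma^{-1}\mu\gamma x\sim x$. Geometrically, this says that $H=H_\Sigma$ has the following property:
$$\text{for every $\nu\in H$ there is $\nu'\in H$ with $\psi\nu=\nu'\psi$.}\tag{5}$$

Suppose there are infinitely many $f$-relations. Then the groups $H_\Sigma$ generate an infinite group $H\subset\mathrm{PGL}_2(k)$ that contains $\Gamma$ and satisfies (5).

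Let $R_n$ be the set of points where the local degree of $\psi^n$ exceeds its inseparable degree. It is finite, it is nonempty since $\deg_s\psi>1$, and it is $H$-stable by (5). As $H$ is infinite, $|R_n|\le2$. Also $R_n=\bigcup_{0\le i<n}\psi^{-i}(R_1)$. So $R=\bigcup_nR_n$ has one or two points, and $\psi^{-1}(R)\subset R$.

If $|R|=2$, then $\psi$ is affine on $Y\setminus R\cong\mathbb G_m$.

If $R=\{\infty\}$, then $\psi$ is a polynomial and $H$ acts on $\mathbb A^1$. Comparing leading coefficients in (5) shows that $\nu'$ is a translation whenever $\nu$ is. So if $H$ contains infinitely many translations, $\psi$ is affine on $\mathbb G_a$ by $(*)$.

Otherwise the translations in $H$ form a finite group stable under infinitely many multipliers, so this group is trivial. Then $H$ is abelian and fixes a point of $\mathbb A^1$, say $0$. Now (5) says that $\psi(az)$ is proportional to $\psi(z)$ for infinitely many $a$. Hence $\psi$ is a monomial, and it is affine on $\mathbb G_m$.

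In every case $\psi$ is affine on an $H$-stable open set. So $f$ is dynamically affine, a contradiction. ∎

## 5. Small abelian points lie on curves

From now on $K$ is a global function field, $k=\bar K$, and $f\in K(x)$ has degree at least $2$.

For each place $v$ of $K$, let $q=q_v$ be the size of the residue field. Fix an extension to $k$ of the absolute value for which a uniformizer has size $1/q$. Write $\delta_v$ for the chordal distance and $y\mapsto\bar y$ for reduction.

Let $h$ be the Weil height for these normalizations, let $\hat h=\hat h_f$ be the canonical height, and fix $C$ with $|\hat h-h|\le C$. By Northcott's theorem, the zeros of $\hat h$ form the set $\mathcal P$ of preperiodic points. This set is infinite [Fa]. The height of a pair $(y,z)$ will mean $\hat h(y)+\hat h(z)$.

The function
$$D_v(y,z)=\max_{\gamma\in G_K}\delta_v(\gamma y,\gamma z)$$
is a $G_K$-invariant ultrametric. If $y\ne z$, then $D_v(y,z)=1$ for almost all $v$, and the product formula gives
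$$-\log D_v(y,z)\le h(y)+h(z).\tag{6}$$

Call $v$ *good* if $f$ has good reduction $\bar f$ at $v$, $\deg_s\bar f=\deg_s f$, and $\log q>2C$. Almost all places are good. For good $v$, define subsets of $\mathbb P^1(k)^2$ by
$$W_v^0=\{(y,z):D_v(y,z)\le q^{-1/q}\},\qquad W_v^1=\{(y,z):D_v(y^q,z)\le q^{-1}\}.$$
Both are stable under $G_K$ and under $(f,f)$. Indeed, $f$ does not increase $\delta_v$. Also $\delta_v(f(y)^q,f(y^q))\le q^{-1}$, because the coefficients of $f$ are congruent to their $q$-th powers.

**Lemma 5.1** (cf. [AZ]). *Let $y\in\mathbb P^1(K^{\rm ab})$. If $v$ is unramified in $K(y)$, with Frobenius $\sigma$, then $(y,\sigma y)\in W_v^1$. If $v$ ramifies in $K(y)$, then $(y,\tau y)\in W^0_v$ for some conjugate $\tau y\ne y$.*

*Proof.* Since $K(y)/K$ is abelian, it suffices to prove the corresponding bound on $\delta_v$ for every point $z$ over $K(y)$. Replacing $z$ by $1/z$, we may assume $z$ is integral. The first assertion is then the definition of Frobenius.

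For the second, let $e$ be the ramification index, and let $I_s$ be the last nontrivial ramification group in the lower numbering. By local class field theory, $I_s$ is a quotient of one graded piece of the unit filtration of $K_v$, so $|I_s|\le q$.

If $I_s$ is the whole inertia group, then $e\le q$. Otherwise let $s'\ge0$ be the preceding jump. By the Hasse–Arf theorem, $(s-s')|I_s|/e$ is a positive integer. In both cases $(s+1)/e\ge1/q$. Any $\tau\ne1$ in $I_s$ moves $y$ and satisfies $|\tau z-z|\le q^{-(s+1)/e}\le q^{-1/q}$. ∎

We use Gubler's equidistribution theorem [Gu, Theorem 1.1] in the following form. Let $X$ be an irreducible projective variety over a function field, with an ample line bundle and a semipositive admissible metric for which $X$ has height zero. Take a generic sequence of points whose heights tend to zero. Then, at each place, their Galois orbits converge weakly on the Berkovich space $X^{\rm an}$ to the normalized Chambert-Loir measure.

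**Lemma 5.2.** *Let $v$ be good and $W=W_v^i$. Let $X\subset\mathbb P^1\times\mathbb P^1$ be an irreducible $(f,f)$-preperiodic subvariety of positive dimension. Suppose that, for every $\varepsilon>0$, the points of $X\cap W$ of height less than $\varepsilon$ are Zariski dense in $X$. Then $X(k)\subset W$.*

*Proof.* Work over a finite extension of $K$ over which $X$ is defined. The canonical metric of $(f,f)$ on $\mathcal O(1,1)$ is semipositive and admissible, and $X$ has height zero because it is preperiodic. Since $k$ is countable, $X\cap W$ contains a generic sequence with heights tending to zero. So the equidistribution theorem applies.

By good reduction, the metric at $v$ comes from the ample bundle $\mathcal O(1,1)$ on the closure of $X$ in the standard integral model. Let $\Xi\subset X^{\rm an}$ be the finite set of points that reduce to generic points of its special fibre. The limit measure gives positive mass to every point of $\Xi$ [CL, §2].

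The function $\delta_v(y^{q^i},z)$ is the model norm of a section of $\mathcal O(q^i,1)$. It is continuous on $X^{\rm an}$, and by the maximum principle [Be, Proposition 2.4.4] it attains its maximum on $\Xi$. It satisfies the bound defining $W$ on all the Galois orbits in the sequence. It therefore satisfies that bound on $\Xi$, and hence on all of $X$. Applying the same argument to each $G_K$-conjugate of $X$ proves the lemma. ∎

**Proposition 5.3.** *For each good $v$ and $i\in\{0,1\}$, there are $\varepsilon>0$ and a possibly empty reduced curve $\Sigma_v^i\subset\mathbb P^1\times\mathbb P^1$ with the following properties.*

*(a) $\Sigma_v^i(k)\subset W_v^i$, and $\Sigma_v^i$ has no horizontal or vertical component.*

*(b) $\Sigma_v^i$ is mapped into itself by $G_K$ and by $(f,f)$.*

*(c) Every point of $W_v^i$ of height less than $\varepsilon$ lies on $\Sigma_v^i$, apart from finitely many points of height zero.*

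*Proof.* Let $Z_\varepsilon$ be the Zariski closure of the points of $W_v^i$ of height less than $\varepsilon$. By Noetherianity, $Z_\varepsilon$ equals a fixed set $Z$ for all small $\varepsilon$. This set is $G_K$-stable, and $(f,f)Z\subset Z$. By Lemma 5.2, it is not the whole surface.

Let $\Sigma_v^i$ be the union of the one-dimensional components of $Z$. Since $(f,f)$ is finite, (b) holds and these components are preperiodic. By Lemma 5.2 they lie in $W_v^i$, which contains no horizontal or vertical line. Finally, $Z\setminus\Sigma_v^i$ is finite, so (c) holds after shrinking $\varepsilon$. ∎

Both projections of $\Sigma_v^i$ have finite fibres. So (b) implies that
$$y\in\mathcal P\iff z\in\mathcal P\qquad\text{for }(y,z)\in\Sigma_v^i(k).\tag{7}$$

**Lemma 5.4.** *$\Sigma_v^0$ is an $f$-relation.*

*Proof.* By (c), any irreducible curve in $W_v^0$ with infinitely many points in $\mathcal P^2$ is a component of $\Sigma_v^0$. This applies to the diagonal and, by (7), to the transpose of each component.

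Suppose $y\sim y'\sim y''$ in $\Omega\setminus k$. The Zariski closure of $(y,y'')$ over $k$ is the projection of the closure of $(y,y',y'')$. It lies in $W^0_v$ by the ultrametric inequality, and it has infinitely many points in $\mathcal P^2$ by (7). So $y\sim y''$, and $\sim$ is an equivalence relation. By (b), $f$ maps classes into classes.

For injectivity, let $X$ be a component on which $f(y)=f(z)$. For infinitely many $y\in\mathbb P^1(k)$, the fibre of $\bar f$ through $\bar y$ has $\deg_s f$ points. Reduction maps the fibre of $f$ through $y$ onto this set, and hence injectively. Since $\bar y=\bar z$ on $X$, the only point of $X$ over such a $y$ is $(y,y)$. So $X$ is the diagonal. ∎

**Lemma 5.5.** *If $\Sigma_v^1\neq\emptyset$, it is the graph of a perfect map $g$ that commutes with $f$ and with $G_K$, and satisfies*
$$\overline{g(y)}=\bar y^{\,q}\qquad(y\in\mathbb P^1(k)).\tag{8}$$

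*Proof.* Let $y\in\mathcal P$, and let $(y,z)$ and $(y,z')$ lie on $\Sigma^1_v$. Then $D_v(z,z')\le1/q$. By (7), $h(z)+h(z')\le2C<\log q$. So $z=z'$ by (6).

The first projection thus has infinitely many one-point fibres, and it is surjective on each component. Hence $\Sigma_v^1$ is irreducible and this projection has separable degree one. So $\Sigma_v^1$ is the graph of a perfect map. The other assertions follow from (a) and (b). ∎

**Corollary 5.6.** *Let $v$ be good. Every $y\in\mathbb P^1(K^{\rm ab})$ that is unramified at $v$ and has sufficiently small canonical height is preperiodic. If infinitely many abelian preperiodic points are unramified at $v$, then $\Sigma_v^1\ne\emptyset$.*

*Proof.* By Lemma 5.1 and (c), such points satisfy $(y,\sigma y)\in\Sigma_v^1$, with finitely many preperiodic exceptions. This proves the second assertion.

If $g(y)=\sigma y$, then $g^n(y)=\sigma^ny=y$ for some $n\ge1$. By (8), $g^n$ is not the identity, so it has finitely many fixed points. The map $f$ sends this finite set into itself. Hence $y$ is preperiodic. ∎

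## 6. Proof of Theorem B when $f$ is not Drinfeld–Lattès

**Lemma 6.1.** *If $f$ is dynamically affine but not Drinfeld–Lattès, then reduction at $v$ is injective on $\mathcal P$ for almost all $v$.*

*Proof.* Take $Y,\mathbf G,\Gamma,\pi,\psi$ as in the definition of a dynamically affine map. For each $\nu\in\Gamma$ we have $\pi\psi\nu=\pi\psi$, so $\psi\nu=\nu'\psi$ for some $\nu'\in\Gamma$. Also $\psi$ has a fixed point in $\mathbf G$, because $\psi-\mathrm{id}$ is surjective.

Suppose $\mathbf G=\mathbb G_a$. If $\nu$ is a translation then so is $\nu'$. Hence $\psi$ descends to an affine map on the quotient by the translations in $\Gamma$. After conjugating $f$, we may therefore assume $\Gamma=\mu_m$ and $\pi=z^m$, with $p\nmid m$.

If $m=1$, move a fixed point to $0$. If $m>1$, then $\psi(\zeta z)=\zeta^{\deg\psi}\psi(z)$ for $\zeta\in\mu_m$. Since $\deg\psi$ is a power of $p$, this forces $\psi(0)=0$. In both cases $\psi$ is additive. As $f$ is not Drinfeld–Lattès, $\psi'(0)\in\bar{\mathbb F}_p$. Let $A=\mathbb F_p[T]$ act on $\mathbf G$ through $T\mapsto\psi$, and let $P\in A$ be the minimal polynomial of $\psi'(0)$.

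If $\mathbf G\neq\mathbb G_a$, take a fixed point of $\psi$ as origin, and put $A=\mathbb Z$ and $P=p$.

In either case, $\pi^{-1}(\mathcal P)$ is the set of preperiodic points of $\psi$. It is contained in the union of $Y\setminus\mathbf G$ and the $A$-torsion of $\mathbf G(k)$.

For almost all $v$, all these data have good reduction, the fibres of $\bar\pi$ are the $\Gamma$-orbits, and reduction is injective on the finite group $\mathbf G(k)[P]$. Every prime $\ell\ne P$ of $A$ acts on the reduced group by a separable isogeny of unchanged degree. So reduction is also injective on $\mathbf G(k)[\ell]$, and therefore on all torsion.

Torsion points reduce into the reduced group, so reduction is injective on $\pi^{-1}(\mathcal P)$. This set is $\Gamma$-stable, so reduction is injective on $\mathcal P$. ∎

Now suppose $f$ is not Drinfeld–Lattès. We can choose a good $v$ for which $\Sigma_v^0$ is the diagonal, as follows.

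- If $f$ is dynamically affine, choose $v$ as in Lemma 6.1. By (7), the only point of $\Sigma^0_v$ over each $y\in\mathcal P$ is $(y,y)$.
- Otherwise there are finitely many $f$-relations, by Proposition 4.1. Each one other than the diagonal lies in $W_v^0$ for only finitely many $v$. By Lemma 5.4, almost every $v$ works.

By Lemma 5.1 and Proposition 5.3(c), only finitely many abelian points of sufficiently small height ramify at $v$, and these are preperiodic. Together with Corollary 5.6, this proves part 1 of Theorem B.

Suppose there are infinitely many abelian preperiodic points. Then infinitely many are unramified at $v$, so the map $g$ of Lemma 5.5 exists. We show that $f$ is isotrivial.

*Suppose $f$ is not dynamically affine.* By Proposition 2.2, alternative (b) of Proposition 3.1 holds, so $g^b=f^a\circ\varphi$. If $\varphi=x$, then by (8) the map $\bar f^a$ acts on $\mathbb P^1(\bar{\mathbb F}_p)$ as $y\mapsto y^{q^b}$. This is impossible: $\bar f^a$ is the identity if $a=0$, and is not injective if $a>0$, since $\deg_s\bar f>1$. So $\varphi=\mu(x^{p^c})$ with $c\ne0$, and $f$ is isotrivial by Lemma 2.1.

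*Suppose $f$ is dynamically affine.* By (8) and Lemma 6.1, $g$ is injective on $\mathcal P$. By (7), $g^{-1}(\mathcal P)=\mathcal P$. Hence $\deg_s g=1$, and $g=\mu(x^{p^c})$. A Möbius map commuting with $f$ has finite order, since it permutes arbitrarily large finite sets $\{y:f^i(y)=f^j(y)\}$. But $g$ has infinite order by (8). So $c\ne0$, and Lemma 2.1 applies again.

Conversely, the preperiodic points of an isotrivial map are defined over $K'\bar{\mathbb F}_p\subset K'^{\,\rm ab}$ for some finite $K'/K$. ∎

## 7. Proof of Theorem B for Drinfeld–Lattès maps

Since $K^{\rm ab}\subset K'^{\,\rm ab}$ for finite $K'/K$, we may enlarge $K$. We assume that $f$ has the form (1), and that $\psi$, $\mu_m$ and all endomorphisms of the Drinfeld module are defined over $K$.

Write $A=\mathbb F_p[T]$, let $a\mapsto\psi_a$ be the Drinfeld module, and let $\Lambda\subset k$ be its torsion submodule. The set $\Lambda$ consists of the finite preperiodic points of $\psi$. Put $\lambda=\psi'(0)$. Since $\lambda\ne0$, equation (1) gives $\psi(\zeta z)=\zeta\psi(z)$ for $\zeta\in\mu_m$. We have the standard relations
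$$\hat h_f(z^m)=m\hat h_\psi(z),\qquad \hat h_\psi(z\pm z')\le\hat h_\psi(z)+\hat h_\psi(z'),\qquad \hat h_\psi(\psi_az)=\deg(\psi_a)\,\hat h_\psi(z).$$

Let $F=\operatorname{End}(\psi)\otimes_A\mathbb F_p(T)$, which is a field, and let $\mathbb A=F\otimes_A\hat A$ be its ring of finite adeles. Put $r'=r/[F:\mathbb F_p(T)]$, so that CM means $r'=1$. Then $\Lambda\cong\mathbb A^{r'}/\mathbb T$, where the adelic Tate module $\mathbb T$ is a compact open subgroup. The theorem of Pink and Rütsche [PR, Theorem 0.2] says that *the image of $G_K$ in $\mathrm{GL}_{r'}(\mathbb A)$ is open.*

Fix a good place $v$ at which $\psi$ has integral coefficients and unit leading coefficient. Let $P\in A$ be the minimal polynomial of $\bar\lambda$. Write $\Lambda=\Lambda_P\oplus\Lambda'$, where $\Lambda_P$ is the $P$-primary part. If $P\nmid a$, then $\psi_a$ has separable reduction. So the kernel of reduction on $\Lambda$ lies in $\Lambda_P$.

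**Lemma 7.1.** *Every component of $\Sigma^0_v$ is the image of $z\mapsto(z^m,(z+t)^m)$ for some $t\in\Lambda_P$.*

*Proof.* The component is periodic, since $\Sigma_v^0$ is an $f$-relation. So its preimage in $\mathbb G_a^2$ under $(z,z')\mapsto(z^m,z'^m)$ has a $(\psi,\psi)$-periodic component $X$. There is a periodic point of $X$ over all but finitely many periodic points of $\psi$. Choose a smooth periodic point $b=(b_1,b_2)$ of $X$, and choose $N$ so that $(\psi^N,\psi^N)$ fixes both $b$ and $X$.

The curve $X_0=X-b$ is invariant and smooth at the origin. Its formal branch there is the graph, over one of the two axes, of a power series $u$ commuting with $\psi^N$.

Let $\exp(z)=z+\cdots$ be the additive power series with $\psi(\exp z)=\exp(\lambda z)$. Then $\exp^{-1}\circ u\circ\exp$ commutes with $z\mapsto\lambda^Nz$. It is therefore linear, since $\lambda$ is not a root of unity. So $u$ is additive and commutes with every $\psi_a$. By irreducibility, $X_0$ is an algebraic subgroup and an $A$-submodule of $\mathbb G_a^2$. Its first projection is surjective with finite kernel, so it contains infinitely many points $(s,s')\in\Lambda'^2$.

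For each such point, the image of $b+(s,s')$ lies in $W_v^0$. Hence, for some $\zeta\in\mu_m$, the torsion point
$$(b_2-\zeta b_1)+(s'-\zeta s)$$
reduces to zero, and so lies in $\Lambda_P$. One value of $\zeta$ occurs infinitely often. For these points, $s'-\zeta s$ is constant, equal to minus the $\Lambda'$-component of $b_2-\zeta b_1$. Thus $X_0$ is a line. It contains the origin, so the constant is zero. Therefore $X$ is the line $z'=\zeta(z+t)$, with $t=\zeta^{-1}b_2-b_1\in\Lambda_P$. ∎

Corollary 5.6, Lemma 5.1, Proposition 5.3(c) and Lemma 7.1 now give the following.

> $(**)$ There is a finite set $\mathcal T\subset\Lambda_P\setminus\{0\}$ such that every nonpreperiodic $y\in K^{\rm ab}$ of sufficiently small height satisfies $(y,\tau y)=(z^m,(z+t)^m)$ for some $\tau\in G_K$, $z\in k$ and $t\in\mathcal T$.

**Part 1 for $m=1$.** This case is the theorem of [DP]. We give a short proof, removing the torsion by a device also used in [Ha].

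By openness, there are a nonconstant $a\in A$ and $\sigma\in G_K$ such that $\sigma$ acts on $\Lambda_P$ as $\psi_a$. Put $\partial u=\sigma u-\psi_au$. If $\partial u$ is torsion, then $\hat h_\psi(u)=\deg(\psi_a)\hat h_\psi(u)$, so $u$ is torsion.

Suppose $y\in K^{\rm ab}$ is nontorsion and has sufficiently small height. Then $\partial y$ is also abelian, nontorsion and of small height. By $(**)$, $\tau\partial y-\partial y=t$ for some $\tau\in G_K$ and some nonzero $t\in\Lambda_P$. Since $\sigma$ and $\tau$ commute on $K^{\rm ab}$, we have $t=\partial(\tau y-y)$. Hence $\tau y-y\in\Lambda$. But $\partial\Lambda\subset\Lambda'$, so $t=0$, a contradiction.

**Part 1 for $m>1$.** Put $K'=K(\mathcal T)$, and take $y,z,t$ as in $(**)$. The point $z$ is separable over $K$. Suppose an element of $G_K$ fixes $K'K^{\rm ab}$ and moves $z$. It sends $z$ to $\zeta z$ for some $\zeta\in\mu_m\setminus\{1\}$, and it fixes $\tau y$. So
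$$(\zeta z+t)^m=(z+t)^m.$$
The linear terms of the two sides differ, so these equations have finitely many solutions. Apart from these, $z$ lies in $K'K^{\rm ab}\subset K'^{\,\rm ab}$. The case $m=1$ over $K'$ then bounds $\hat h_f(y)=m\hat h_\psi(z)$ from below.

**Part 2.** If $r'=1$, the Galois action on $\Lambda$ is abelian. Since $\Lambda$ is separable over $K$, all preperiodic points of $f$ are abelian.

Suppose $r'\ge2$. Choose $u\in\mathbb A^\times$ close to $1$ with $u-1\in\mathbb A^\times$. This is possible because only finitely many residue fields have two elements. The open Galois image contains the diagonal matrices with one entry $u$ and the others $1$. It also contains the elementary matrices $1+cE_{ij}$, for all $i\neq j$ and some $c\in\mathbb A^\times$. So the matrices $1+bE_{ij}$, with $b=(u-1)c$, are images of commutators in $G_K$.

Let $z\in\Lambda$ satisfy $z^m\in K^{\rm ab}$. Each matrix $1+bE_{ij}$ multiplies $z$ by an element of $\mu_m$ and has order $p$, so it fixes $z$. Thus any lift $\tilde z\in\mathbb A^{r'}$ satisfies $bE_{ij}\tilde z\in\mathbb T$ for all $i\ne j$. These conditions confine $\tilde z$ to a compact set, whose image in $\mathbb A^{r'}/\mathbb T$ is finite. So $f$ has only finitely many abelian preperiodic points. This completes the proof of Theorem B. ∎

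## 8. Proof of Theorem A

**1 ⇒ 2.** Since $f$ is separable, it has finitely many critical points, and their forward orbits are defined over one finite extension $K_1$ of $K$. The backward orbit of $\alpha$ is infinite and has bounded height. By Northcott's theorem, it contains a point $\beta\notin\mathbb P^1(K_1)$.

Every $f^n$ is unramified over $\beta$. So the backward orbit of $\beta$ is infinite and separable over $K(\beta)$. Choose a finite extension $K'\supset K(\beta)$ such that $G_{K'}$ has abelian image in $G_\infty(f,\alpha)$. Then the backward orbit of $\beta$ lies in $\mathbb P^1(K'^{\,\rm ab})$.

**2 ⇒ 3.** A point of $f^{-n}(\alpha)$ has canonical height $(\deg f)^{-n}\hat h(\alpha)$. Part 1 of Theorem B, applied over $K'$, forces $\hat h(\alpha)=0$. So $\alpha$ and all its iterated preimages are preperiodic, and part 2 applies.

**3 ⇒ 1.** The backward orbit consists of preperiodic points. By part 2 of Theorem B, these are abelian over a finite extension of $K$. ∎

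**Remark.** Separability cannot be dropped from Theorem A. The map $f=x^{p^2}+tx^p$ over $\mathbb F_p(t)$ is neither isotrivial nor of the form (1). Yet $f^{-n}(0)$ is a cyclic $\mathbb F_p[T]/(T^n)$-module, with $T$ acting as $f$, so $G_\infty(f,0)$ is abelian.
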